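\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}

\title[The typical induced toral rotation is mixing]{The typical induced rotation of a higher-dimensional torus is mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and main results}

How much randomness can be produced by cutting a space into finitely many pieces and rearranging them rigidly? A first test is mixing. A transformation $T$ preserving a probability measure $\mu$ is \emph{mixing} if $\mu(T^{-n}A\cap B)\to\mu(A)\mu(B)$ for all measurable $A,B$, and likewise for flows.

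In dimension one this test always fails. Katok \cite{katok}, extending work of Kochergin \cite{koch}, proved that no interval exchange transformation (IET) is mixing. He proved the same for special flows over IETs under roofs of bounded variation, and for the billiard flow on each invariant surface of a rational polygon. The reason is that a definite part of the space keeps returning close to where it started. Chaika and Davis \cite{CD} showed that for a minimal IET this happens in every time window $[n,Cn]$ with $n$ large, and deduced that the typical measure preserving transformation is not isomorphic to an IET. The simplest IETs after rotations are the first return maps of a circle rotation to an arc, which exchange three intervals. These are even spectrally disjoint from all mixing systems \cite{berk}.

We show that in higher dimensions the opposite is true, already for the most basic examples and for typical parameters. Let $\T^k=\R^k/\Z^k$ with $k\geq2$, and let $R_\alpha x=x+\alpha$. We write $|A|$ for the Lebesgue measure of a set and $|v|$ for the maximum norm of a vector.

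\begin{defin}
A bounded function $\phi:\T^k\to\R$ is \emph{piecewise Lipschitz} if there are a constant $C$ and a set $\Sigma$, which is a finite union of compact subsets of embedded $C^1$ hypersurfaces, so that $|\phi(x+v)-\phi(x)|\leq C|v|$ whenever the segment from $x$ to $x+v$ misses $\Sigma$. It has a \emph{jump of size $J>0$} at $p$ if, near $p$, the set $\Sigma$ is a single hypersurface through $p$, and $\phi$ has limits at $p$ from the two sides which differ by $J$. Two jumps are \emph{transverse} if the tangent hyperplanes at the two points are not parallel.
\end{defin}

For instance, the indicator function of a box, a ball, or any $k$-dimensional convex polytope in $(0,1)^k$ is piecewise Lipschitz and has two transverse jumps.

\begin{thm}\label{thm:main}
Let $P\subset\T^k$ be a set whose indicator function is piecewise Lipschitz and has two transverse jumps. For Lebesgue almost every $\alpha$, the first return map of $R_\alpha$ to $P$ is mixing.
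\end{thm}

When $R_\alpha$ is minimal the return times are bounded. So if $P$ is a rectangle in $\T^2$, the first return map cuts $P$ into finitely many rectangles and translates each of them: it is a \emph{rectangle exchange transformation} \cite{haller}. Thus there are mixing rectangle exchanges. We know of no earlier example of a mixing piecewise isometry with finitely many polygonal pieces.

Katok's theorem on billiards also fails one dimension up. The table is a cube with a box standing on one corner of its top face.

\begin{thm}\label{thm:billiard}
For almost every $(a,b,c)\in(0,1)^2\times(0,\infty)$, the billiard flow in the polyhedron
$$[0,1]^3\ \cup\ \big([0,a]\times[0,b]\times[1,1+c]\big),$$
restricted to the invariant set of states with velocity $(\pm a,\pm b,\pm c)$, is mixing with respect to volume.
\end{thm}

Behind both theorems is a result about flows. Let $\phi\geq0$ be piecewise Lipschitz with $\bar\phi=\int\phi>0$, and let $R_\alpha$ be minimal. The \emph{special flow} $\Phi_t$ is the flow $(x,s)\mapsto(x,s+t)$ on the quotient of $\T^k\times\R$ by $(x,s)\sim(x+\alpha,s-\phi(x))$. We identify this quotient with $M=\{(x,s):0\leq s<\phi(x)\}$, carrying Lebesgue measure. Put $U_tf=f\circ\Phi_t$ and $e(s)=\exp(2\pi\sqrt{-1}\,s)$. A number $\lambda$ is an \emph{eigenvalue} if $U_tf=e(\lambda t)f$ for some nonzero $f\in L^2(M)$.

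\begin{thm}\label{thm:flow}
Let $\phi\geq0$ be piecewise Lipschitz with transverse jumps of sizes $J_1,J_2$, and let $\cE=J_1^{-1}\Z\cup J_2^{-1}\Z$. For almost every $\alpha$ the following holds: if $f\in L^2(M)$ is orthogonal to the eigenfunctions with eigenvalue in $\cE$, then $U_tf\to0$ weakly as $t\to\infty$. In particular the flow is mixing unless it has a nonzero eigenvalue in $\cE$.
\end{thm}

Both parts of the hypothesis matter. A smooth roof is cohomologous to a constant for almost every $\alpha$. If $P$ is an arc times $\T^{k-1}$, all jumps are parallel, and the first return map has an IET as a factor. We do not exhibit an explicit $\alpha$, and Theorem \ref{thm:billiard} says nothing about other directions.

The closest earlier results use specially constructed sets or rotations. Friedman and Ornstein \cite{FO} showed that every ergodic transformation induces a mixing one on suitable measurable sets. Fayad \cite{fayad} built mixing analytic special flows over certain Liouville rotations of $\T^2$, in which the two coordinates take turns stretching the Birkhoff sums. Fr\k{a}czek and Lema\'nczyk studied piecewise smooth roofs on $\T^2$ such as $A\{x_1\}+B\{x_2\}+C$ with $A,B,C>0$. They proved weak mixing over every minimal rotation \cite{FL1}, and mixing over an uncountable set of rotations with unbounded partial quotients \cite{FL2}. By Theorem \ref{thm:flow} and \cite{FL1}, the flow under this roof is mixing over almost every rotation.

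The proof studies how Birkhoff sums vary on cubes of side a little more than $1/n$. Let $S_n(x)=\sum_{0\leq i<n}\phi(x+i\alpha)$, extended to $n\in\Z$ as a cocycle, and put
$$G^\lambda_{n,r}(x)=\frac1{(2r)^k}\int_{|v|\leq r}e\big(\lambda S_n(x+v)\big)\,dv.$$
Call $\alpha$ \emph{Diophantine} if $\inf_{q\in\Z^k\setminus\{0\}}|q|^{k+1}\dist(q\cdot\alpha,\Z)>0$. Almost every $\alpha$ is Diophantine. Throughout,
$$\gamma=\frac1{4k+6},\qquad\delta=\frac\gamma5.$$
The \emph{spectral measure} $\sigma_f$ is defined by $\langle U_tf,f\rangle=\int e(\lambda t)\,d\sigma_f(\lambda)$.

\begin{prop}\label{prop:criterion}
Let $\alpha$ be Diophantine, let $\phi\geq0$ be piecewise Lipschitz with $\bar\phi>0$, and let $\cE\subset\R$ be a Borel set. Suppose that $\rho_n=O(n^{\delta-1})$ and that $\|G^\lambda_{n,\rho_n}\|_2\to0$ for every $\lambda\notin\cE$. Then $U_tf\to0$ weakly whenever $\sigma_f(\cE)=0$.
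\end{prop}

\begin{prop}\label{prop:decay}
Let $\phi$ and $\cE$ be as in Theorem \ref{thm:flow}. There is a sequence $\rho_n=O(n^{\delta-1})$ so that for almost every $\alpha$ we have $\|G^\lambda_{n,\rho_n}\|_2\to0$ for every $\lambda\notin\cE$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:flow} assuming Propositions \ref{prop:criterion} and \ref{prop:decay}]
The set $\cE$ is countable, so $\sigma_f(\cE)=0$ exactly when $f$ is orthogonal to the eigenfunctions with eigenvalue in $\cE$. The flow is ergodic because $R_\alpha$ is. This gives Theorem \ref{thm:flow}.

Now let $\phi$ be the indicator function of $P$, so that $\cE=\Z$. The special flow is the suspension, with constant roof $1$, of the first return map $T$. Since $T$ is ergodic, the eigenfunctions with eigenvalue $j\in\Z$ are the multiples of $e(js)$. If $f\in L^2(P)$ has mean zero, then $(x,s)\mapsto f(x)$ is orthogonal to all of them. Taking $t$ to be an integer, we get $f\circ T^n\to0$ weakly.
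\end{proof}

\section{Proof of Proposition \ref{prop:criterion}}

Two nearby points stay nearby under the flow, apart from a time lag given by the difference of their Birkhoff sums. So averaging $U_tf$ over a small cube amounts to convolving it in time with the distribution of these lags. The Fourier transform of that distribution has modulus $|G^\lambda_{n,r}|$. The distribution depends on the point, and we deal with this by using a rate of equidistribution. In this section, constants may depend on $\alpha$, $\phi$ and the test functions.

\begin{lem}\label{lem:equi}
Let $W\geq1$ and $|u|\leq1$. Suppose that $|u(x+v)-u(x)|\leq W|v|$ whenever the segment from $x$ to $x+v$ misses $\Sigma+i\alpha$ for all $|i|\leq W$. Then for every $x$ and every $h\geq1$,
$$\Big|\frac1h\sum_{0\leq i<h}u(x+i\alpha)-\int u\Big|\leq CWh^{-\gamma}.$$
\end{lem}

\begin{proof}
First consider a function with Lipschitz norm $L$. Its Fej\'er mean of order $B\geq2$ approximates it uniformly within $CL(\log B)/B$. This mean has $O(B^k)$ nonconstant terms, and by the Diophantine condition each has Birkhoff sums $O(LB^{k+1})$. Taking $B$ of order $h^{1/(2k+2)}$ shows that the error for such a function is at most $CLh^{-2\gamma}$.

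Now put $\epsilon=h^{-\gamma}$ and
$$u^+(x)=\sup_v\big(u(x+v)-2|v|/\epsilon\big),\qquad u^-(x)=\inf_v\big(u(x+v)+2|v|/\epsilon\big),$$
treating real and imaginary parts separately. Then $u^-\leq u\leq u^+$, and $u^\pm$ have Lipschitz norm $O(1/\epsilon)$. Only vectors with $|v|\leq\epsilon$ matter in these formulas. So $u^+-u^-\leq2W\epsilon$ outside the $\epsilon$-neighborhoods of the sets $\Sigma+i\alpha$, which have total measure $O(W\epsilon)$. The error for $u$ is therefore $O(W\epsilon+h^{-2\gamma}/\epsilon)$.
\end{proof}

In particular, uniformly in $x$,
\begin{equation}\label{eq:dev}
S_n(x)=n\bar\phi+O(|n|^{1-\gamma}).
\end{equation}

Let $f_0$ be smooth and compactly supported in the interior of $M$. Such functions are dense in $L^2(M)$. As a function on $\T^k\times\R$, the corresponding element of $L^2(M)$ is
$$f(x,s)=\sum_{i\in\Z}f_0\big(x+i\alpha,\,s-S_i(x)\big),$$
and it satisfies $f(x,s)=f(x+n\alpha,s-S_n(x))$ for all $n$. At most one term of the sum is nonzero, and by \eqref{eq:dev} its index has $|i|\leq C(|s|+1)$. Hence $f$ is bounded and Lipschitz in $s$, and
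\begin{equation}\label{eq:cont}
|f(x+v,s)-f(x,s)|\leq C(|s|+1)|v|
\end{equation}
provided the segment from $x$ to $x+v$ misses $\Sigma+i\alpha$ for all $|i|\leq C(|s|+1)$.

\begin{lem}\label{lem:corr}
Uniformly in $z\in M$, $w\in\R$ and $H\geq1$,
$$\frac1H\int_0^Hf(\Phi_{\tau+w}z)\overline{f(\Phi_\tau z)}\,d\tau=\frac{\langle U_wf,f\rangle}{\bar\phi}+O\big((|w|+1)H^{-\gamma}\big).$$
\end{lem}

\begin{proof}
Let $u(x)=\int f(x,s+w)\overline{f_0(x,s)}\,ds$, so that $\int u=\langle U_wf,f\rangle$. By \eqref{eq:cont}, a fixed multiple of $u$ satisfies the hypothesis of Lemma \ref{lem:equi} with $W=C(|w|+1)$. If $z=(x,s)$, the integral over $[0,H]$ equals $\sum_{0\leq i<h}u(x+i\alpha)+O(1)$, where $h$ is chosen with $S_h(x)=H+O(1)$. By \eqref{eq:dev}, $h=H/\bar\phi+O(H^{1-\gamma})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Let $f,g$ come from functions $f_0,g_0$ as above. Given a large $t$, put $n=\lfloor t/\bar\phi\rfloor$ and $\rho=\rho_n$. Let $\E_v$ denote the average over $|v|\leq\rho$, and set
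$$\psi_v(x)=\phi(x+v)-\phi(x),\qquad\zeta_v(x)=S_n(x+v)-S_n(x).$$
We have $\|\psi_v\|_1=O(\rho)$, and so $\|\zeta_v\|_1=O(n^\delta)$. For $z=(x,s)\in M$ write $\zeta_v(z)=\zeta_v(x)$, and define
$$\Theta(z,z')=\E_v\,f\big(\Phi_{-\zeta_v(z)}z'\big).$$

For bounded $s$, the number $s'=s+t-S_n(x+v)$ is $O(n^{1-\gamma})$ by \eqref{eq:dev}. Also
$$f(x+v,s+t)=f(x+n\alpha+v,s'),\qquad f(x,s+t-\zeta_v(x))=f(x+n\alpha,s').$$
By \eqref{eq:cont} these two values differ by $O(\rho n^{1-\gamma})$, outside a set of $x$ of measure $O(\rho n^{1-\gamma})$. Note that $\rho n^{1-\gamma}\to0$. In the formula $\langle U_tf,g\rangle=\iint f(x,s+t)\overline{g_0(x,s)}\,dx\,ds$, replace $x$ by $x+v$ and average over $v$. Since $g_0$ is Lipschitz, we obtain
\begin{equation}\label{eq:step1}
|\langle U_tf,g\rangle|^2\leq\|g\|_2^2\int_M|\Theta(z,\Phi_tz)|^2\,dz+o(1).
\end{equation}

Next we use that the lags are nearly constant along orbits. Let $H=n^{1/2}$. For $0\leq\tau\leq H$, the point $\Phi_\tau z$ lies above $x+i\alpha$ for some $0\leq i\leq CH$, so
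$$|\zeta_v(\Phi_\tau z)-\zeta_v(z)|\leq\sum_{0\leq i\leq CH}\big(|\psi_v(x+i\alpha)|+|\psi_v(x+(n+i)\alpha)|\big).$$
The right side has integral $O(H\rho)=o(1)$. The flow preserves measure and $f$ is Lipschitz along it. Replacing $z$ by $\Phi_\tau z$ and averaging over $\tau$ thus gives
$$\int_M|\Theta(z,\Phi_tz)|^2\,dz=\int_M\frac1H\int_0^H|\Theta(z,\Phi_{t+\tau}z)|^2\,d\tau\,dz+o(1).$$

Expand the square as an average over two vectors $v,v'$. By Markov's inequality, $|\zeta_v(z)-\zeta_{v'}(z)|\leq n^{2\delta}$ outside a proportion $o(1)$ of the triples $(z,v,v')$. As $n^{2\delta}H^{-\gamma}\to0$, Lemma \ref{lem:corr} shows that the last expression is, up to $o(1)$,
$$\frac1{\bar\phi}\int_M\E_v\E_{v'}\big\langle U_{\zeta_{v'}(z)-\zeta_v(z)}f,f\big\rangle\,dz=\frac1{\bar\phi}\int_\R\int_{\T^k}|G^\lambda_{n,\rho}(x)|^2\phi(x)\,dx\,d\sigma_f(\lambda).$$
By \eqref{eq:step1} and dominated convergence,
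$$\limsup_{t\to\infty}|\langle U_tf,g\rangle|^2\leq\frac{\sup\phi}{\bar\phi}\,\|g\|_2^2\,\sigma_f(\cE).$$
Both sides are continuous functions of $f,g\in L^2(M)$, so this holds for all $f$ and $g$.
\end{proof}

\section{Proof of Proposition \ref{prop:decay}}\label{sec:decay}

The norm of $G^\lambda_{n,r}$ decreases as we average over larger and larger cubes, so at most scales it barely changes. At such a scale, nearby points have nearly the same local average. We follow a pair of nearby points under the rotation until a jump passes between them. This changes their relative phase, so the averages can agree both before and after only if they are small. The use of a controlled drift between nearby orbits goes back to \cite{JRS,ratner}, and the choice of scale is the usual energy increment argument.

The argument can fail if a jump met at time $i$ is cancelled by another met near time $n+i$. In dimension one, Katok's theorem implies that it must fail for some $n$. Here we use whichever of the two jumps is not cancelled, in the spirit of Fayad's alternation between coordinates \cite{fayad}. Cancelling both is a condition of codimension two on $\alpha$, while the choice of $n$ supplies only one parameter.

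The section is organized as follows. After fixing notation we define regular and blocked scales. Lemma \ref{lem:drift} carries out the argument above at a scale that is regular and not blocked. Lemmas \ref{lem:regular} and \ref{lem:blocked} show that for almost every $\alpha$ there are many such scales for \emph{every} large $n$.

Since $\R\setminus\cE$ is a countable union of compact sets, it suffices to treat $\lambda$ in a fixed compact set $\Lambda\subset\R\setminus\cE$. The sequence $\rho_n$ will not depend on $\Lambda$. In this section, constants depend only on $\phi$ and $\Lambda$.

Let $p_1,p_2$ be the two jumps, let $H_1,H_2$ be the tangent hyperplanes there, and let $3\theta>0$ be the angle between them. A \emph{sheet} is the graph in $\R^k$ of a $\beta$-Lipschitz function defined on a hyperplane, which we call its \emph{base}. Fix $\beta$ small in terms of $\theta$ and $k$. If the bases of two sheets $F,F'$ make an angle at least $\theta$, then for every cube $\mathcal C$ of side $R$ and every $r>0$,
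\begin{equation}\label{eq:trans}
\big|\{x\in\mathcal C:\dist(x,F)\leq r,\ \dist(x,F')\leq r\}\big|\leq Cr^2R^{k-2}.
\end{equation}
Indeed, the signed heights above $F$ and $F'$, together with $k-2$ linear coordinates along the intersection of the bases, form a bi-Lipschitz coordinate system.

Cover $\Sigma$ by finitely many \emph{patches}, meaning projections to $\T^k$ of compact subsets of sheets. Let $\Sigma_r$ be the closed $r$-neighborhood of their union, so $|\Sigma_r|\leq Cr$. For $m=1,2$, let $Z_m$ be the union of the patches whose base makes an angle less than $\theta$ with $H_m$. The bases of a patch in $Z_1$ and a patch in $Z_2$ make an angle at least $\theta$.

Let $w_m$ be a coordinate vector making the largest angle with $H_m$. Let $\Gamma_m\subset\Sigma$ be a small closed disc around $p_m$, lying in a sheet with base $H_m$, and put
$$D_{m,r}=\{p-sw_m:p\in\Gamma_m,\ 0<s<r\}.$$
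For small $r$ this parametrization is injective, with Jacobian bounded above and below, so $|D_{m,r}|\geq r/C$. If $y\in D_{m,r}$, then $y$ and $y+rw_m$ are close to $p_m$ and on opposite sides of $\Sigma$. Since $e(\lambda J_m)\neq1$ on $\Lambda$, we may take $\Gamma_m$ so small that for all small $r$,
\begin{equation}\label{eq:jump}
\big|e\big(\lambda(\phi(y+rw_m)-\phi(y))\big)-1\big|\geq1/C\qquad(y\in D_{m,r},\ \lambda\in\Lambda).
\end{equation}
To measure how much of a translate of $\Gamma_m$ runs along $Z_m$, set
$$\chi_{m,r}(y)=\operatorname{area}\{p\in\Gamma_m:\dist(p+y,Z_m)\leq r\}.$$
For all $y\in\T^k$ and small $r$,
\begin{align}
|D_{m,r}\cap(\Sigma_r-y)|&\leq Cr\,\chi_{m,2r}(y)+Cr^2,\label{eq:chi1}\\
r\,\chi_{m,r}(y)&\leq C\,|\Sigma_{2r}\cap(\Sigma_{2r}-y)|.\label{eq:chi2}
\end{align}
Both follow from the parametrization of $D_{m,r}$. The term $Cr^2$ accounts, by \eqref{eq:trans}, for the patches that are not in $Z_m$.

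Given a large $n$, let $N$ be the power of two with $N\leq n<2N$, and let $\kappa$ be the integer with $2^\kappa\leq\log_2N<2^{\kappa+1}$. Put
$$\eta=\frac1{2\kappa^2},\qquad K=\eta^{-12}.$$
Thus $K$ is an even integer, and $1/\eta=O((\log\log n)^2)$. A \emph{scale} is a number $r=K^{-j}$ with $j\geq3$ an integer. To it we attach two integer times,
$$\ell=\ell(r)=\eta^{28}/r,\qquad Q=Q(r)=\eta^{-2}/r.$$
Let $\cR_N$ be the set of scales in $[N^{-1},N^{\delta-1}]$, and let $\rho_n$ be the largest of them. Their number is
$$L=\frac{\delta\log N}{\log K}+O(1).$$
Finally, let $n'$ be the largest multiple of $\ell(\rho_n)$ not exceeding $n$. For a given $N$ it takes at most $N^{\delta+o(1)}$ values, and $|n-n'|\leq\ell(r)$ for every $r\in\cR_N$.

\begin{defin}
A scale $r$ is \emph{regular} for $\alpha$ if
\begin{enumerate}[label=(\alph*)]
\item\label{reg:hit} for $m=1,2$, the set of $x$ with $x+i\alpha\notin D_{m,r}$ for all $0\leq i<Q$ has measure at most $\eta$, and
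\item\label{reg:sep} $\displaystyle\sum_{0<|i|\leq4\ell}|\Sigma_{8Kr}\cap(\Sigma_{8Kr}-i\alpha)|\leq\eta^3r$.
\end{enumerate}
For a scale $r\in\cR_N$ and $s>0$, write
$$\Psi_{m,s}(\alpha)=\sum_{|i-n'|\leq2\ell(r)}\chi_{m,s}(i\alpha).$$
We say that $r$ is \emph{blocked} for $\alpha$ and $n$ if $\Psi_{m,2r}(\alpha)>\eta^3$ for both $m=1$ and $m=2$.
\end{defin}

Fix $\lambda\in\Lambda$ and abbreviate $G^\lambda_{n,r}$ to $G_r$. Divide the cube $[-r,r]^k$ into $K^k$ equal cubes. Then $G_r$ is the average of the functions $G_{r/K}(\cdot+y)$ over their centers $y$, so
$$\Delta(r):=\|G_{r/K}\|_2^2-\|G_r\|_2^2=K^{-k}\sum_y\|G_{r/K}(\cdot+y)-G_r\|_2^2\geq0.$$
Because $K$ is even, the centers split into pairs $y,\,y+rw_m$. It follows that
\begin{equation}\label{eq:energy}
\|G_{r/K}(\cdot+rw_m)-G_{r/K}\|_2^2\leq4\Delta(r).
\end{equation}

\begin{lem}\label{lem:drift}
If $n$ is large and $r\in\cR_N$ is regular and not blocked, then
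$$\|G_{r/K}\|_1\leq C\eta+C\eta^{-30}\Delta(r)^{1/2}.$$
\end{lem}

\begin{proof}
Choose $m$ with $\Psi_{m,2r}(\alpha)\leq\eta^3$. Write $G=G_{r/K}$, $D=D_{m,r}$ and $x'=x+rw_m$, and put
$$\psi(x)=\phi(x')-\phi(x),\qquad V(x)=|G(x')-G(x)|.$$
Call $y\in D$ \emph{isolated} if $y+i\alpha\notin\Sigma_r$ whenever $0<|i|\leq\ell$ or $|i-n|\leq\ell$. For such $y$ and $i$ we have $\psi(y+i\alpha)=O(r)$. By \ref{reg:sep} and \eqref{eq:chi1}, the points of $D$ that are not isolated have measure at most
$$\eta^3r+Cr\Psi_{m,2r}(\alpha)+C\ell r^2\leq C\eta^3r.$$

Consider the points $x$ with the following two properties:
\begin{enumerate}[label=(\roman*)]
\item\label{x:hit} $x+q_0\alpha$ is an isolated point of $D$ for some $0\leq q_0<Q$;
\item\label{x:miss} none of $x+i\alpha$, $x'+i\alpha$, $x+(n+i)\alpha$, $x'+(n+i)\alpha$ with $|i|\leq2Q$ lies in $\Sigma_{r/K}$.
\end{enumerate}
By \ref{reg:hit}, the remaining points have measure at most $\eta+CQ\eta^3r+CQr/K\leq C\eta$.

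Fix $x$ satisfying \ref{x:hit} and \ref{x:miss}. For $|q|\leq2Q$ let
$$a_q(x)=S_n(x+q\alpha)-S_n(x)=S_q(x+n\alpha)-S_q(x).$$
By \ref{x:miss}, $a_q(x+v)=a_q(x)+O(Qr/K)$ for $|v|\leq r/K$. Hence
$$G(x+q\alpha)=e(\lambda a_q(x))\,G(x)+O(\eta),$$
and the same holds for $x'$. With $b_q=a_q(x)-a_q(x')$, this gives
\begin{equation}\label{eq:V}
V(x+q\alpha)=|G(x')-e(\lambda b_q)G(x)|+O(\eta).
\end{equation}

We compare times before and after $q_0$. Let $1\leq h\leq\ell$, and put $q=q_0+1-h$ and $q'=q_0+h$. By \ref{x:hit},
$$b_{q'}-b_q=\sum_{q\leq i<q'}\big(\psi(x+i\alpha)-\psi(x+(n+i)\alpha)\big)=\psi(x+q_0\alpha)+O(\ell r).$$
Since $\ell r=\eta^{28}$ is small, \eqref{eq:jump} gives $|e(\lambda b_{q'})-e(\lambda b_q)|\geq1/C$. By \eqref{eq:V} and the triangle inequality,
$$|G(x)|\leq C\big(V(x+q\alpha)+V(x+q'\alpha)+\eta\big).$$
Averaging over $h$,
$$|G(x)|\leq C\eta+\frac C\ell\sum_{|q|\leq2Q}V(x+q\alpha).$$
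Now integrate, using $|G|\leq1$ on the remaining points. As $Q/\ell=\eta^{-30}$, the lemma follows from \eqref{eq:energy}.
\end{proof}

\begin{lem}\label{lem:regular}
For almost every $\alpha$ and all large $N$, at most $L/10$ of the scales in $\cR_N$ are not regular.
\end{lem}

\begin{proof}
If $x$ and $\alpha$ are independent and uniform on $\T^k$, the points $x+i\alpha$, $i\in\Z$, are uniform and pairwise independent. By Chebyshev's inequality, the measure in \ref{reg:hit} has mean at most $1/(Q|D_{m,r}|)\leq C\eta^2$ over $\alpha$. The sum in \ref{reg:sep} has mean
$$8\ell\,|\Sigma_{8Kr}|^2\leq C\ell K^2r^2=C\eta^4r.$$
By Markov's inequality, a given scale fails to be regular with probability at most $C\eta$.

Fix $\kappa$ and consider all scales $r\geq2^{-2^{\kappa+1}}$. For each $N$ belonging to this $\kappa$, they include $\cR_N$, and there are at most $2\log N/\log K\leq3L/\delta$ of them. By Markov's inequality again, the probability that more than a proportion $\delta/30$ of them fail to be regular is at most $C\eta\leq C/\kappa^2$. This is summable in $\kappa$, so the Borel--Cantelli lemma applies.
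\end{proof}

\begin{lem}\label{lem:blocked}
For almost every $\alpha$ and all large $n$, at most $4L/5$ of the scales in $\cR_N$ are both regular and blocked.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:decay} assuming Lemma \ref{lem:blocked}]
Let $\alpha$ satisfy Lemmas \ref{lem:regular} and \ref{lem:blocked}, and let $\lambda\in\Lambda$. For large $n$, at least $L/10$ scales in $\cR_N$ are regular and not blocked. The sum $\sum_{r\in\cR_N}\Delta(r)$ telescopes and is at most $1$, so one of these scales has $\Delta(r)\leq10/L$. Since $\Delta\geq0$ and $|G_{r/K}|\leq1$, Lemma \ref{lem:drift} gives
$$\|G_{\rho_n}\|_2^2\leq\|G_{r/K}\|_2^2\leq\|G_{r/K}\|_1\leq C\eta+C\eta^{-30}L^{-1/2}.$$
The right side tends to zero, because $\eta\to0$, while $1/\eta=O((\log\log n)^2)$ and $L\geq(\log n)^{1/2}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:blocked}]
Whether a scale is blocked depends on $n$ only through $N$ and $n'$. Fix these, and fix $r\in\cR_N$. Since $\ell\leq\eta^{28}N$, all indices $i$ in the sums $\Psi_{m,s}$ lie in $[N/2,3N]$.

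\medskip
\noindent\textbf{Sublemma:} Divide a cube $\mathcal C$ of side $Kr/N$ into $K^k$ cubes of side $r/N$. The proportion of these that contain an $\alpha$ for which $r$ is regular and blocked is at most $CK^{-3/2}$.

\begin{proof}
We may assume that $r$ is regular for some $\alpha_0\in\mathcal C$. We first show that
\begin{equation}\label{eq:coarse}
\Psi_{m,4Kr}(\alpha_0)\leq C\qquad(m=1,2).
\end{equation}
Let $A=\Sigma_{8Kr}$ and $B(x)=\sum_{|i|\leq2\ell}1_A(x+i\alpha_0)$. Every integer of absolute value at most $2\ell$ is a difference of two indices of this sum in more than $2\ell$ ways. So by the Cauchy--Schwarz inequality and \ref{reg:sep},
\begin{align*}
2\ell\sum_{|i-n'|\leq2\ell}|A\cap(A-i\alpha_0)|&\leq\int B(x)B(x+n'\alpha_0)\,dx\\
&\leq\|B\|_2^2\leq(4\ell+1)(|A|+\eta^3r)\leq C\ell Kr.
\end{align*}
Together with \eqref{eq:chi2} this proves \eqref{eq:coarse}.

Next fix indices $i_1,i_2$ and points $y_1\in\Gamma_1$, $y_2\in\Gamma_2$. Consider the set of $\alpha\in\mathcal C$ with
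\begin{equation}\label{eq:both}
\dist(y_m+i_m\alpha,Z_m)\leq5r\qquad\text{for }m=1,2.
\end{equation}
As $\alpha$ ranges over $\mathcal C$, the point $y_m+i_m\alpha$ ranges over a cube of side at most $3Kr$. So this set is empty unless $\dist(y_m+i_m\alpha_0,Z_m)\leq4Kr$ for both $m$. Moreover, that cube comes near only boundedly many lifts of patches to $\R^k$. Translates and dilates of sheets are sheets. So the $m$-th condition in \eqref{eq:both} places $\alpha$ within $10r/N$ of one of boundedly many sheets, whose bases make an angle less than $\theta$ with $H_m$. By \eqref{eq:trans}, the set has measure at most $CK^{-2}|\mathcal C|$.

Integrate over $y_1,y_2$ and sum over $i_1,i_2$. Using \eqref{eq:coarse}, we get
$$\frac1{|\mathcal C|}\int_{\mathcal C}\Psi_{1,5r}(\alpha)\Psi_{2,5r}(\alpha)\,d\alpha\leq CK^{-2}\,\Psi_{1,4Kr}(\alpha_0)\Psi_{2,4Kr}(\alpha_0)\leq CK^{-2}.$$
On a cube of side $r/N$ each point $i\alpha$ moves by at most $3r$. So if $r$ is blocked at one point of such a cube, then $\Psi_{1,5r}\Psi_{2,5r}>\eta^6=K^{-1/2}$ on all of it. Markov's inequality finishes the proof.
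\end{proof}

The partitions of $[0,1)^k$ into cubes of side $K^{-j}/N$ are nested. Apply the sublemma successively, from the largest scale to the smallest. We find that $u$ given scales of $\cR_N$ are all regular and blocked with probability at most $(CK^{-3/2})^u$. There are at most $2^L$ sets of scales. Also $K^L=N^{\delta+o(1)}$, and $(2C)^L=N^{o(1)}$ because $K\to\infty$. So the probability that more than $4L/5$ scales are regular and blocked is at most
$$2^L(CK^{-3/2})^{4L/5}=N^{-6\delta/5+o(1)}.$$
Summing over the $N^{\delta+o(1)}$ values of $n'$ gives $N^{-\delta/5+o(1)}$. This is summable as $N$ runs over the powers of two, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:billiard}}

The direction is chosen so that a visit to the upper box delays the ball without displacing it.

\begin{lem}\label{lem:unfold}
The flow in Theorem \ref{thm:billiard} is the special flow over the rotation of $\T^2$ by $\alpha=(a/c,b/c)$ under the roof
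$$\phi=\frac2c+2\cdot1_P,\qquad P=\Big[-\frac a2,\frac a2\Big]\times\Big[-\frac b2,\frac b2\Big].$$
\end{lem}

\begin{proof}
In the cube, record the horizontal state by $x\in[-\frac12,\frac12)^2=\T^2$, where $2|x_m|$ is the $m$-th coordinate of the ball and the sign of $x_m$ is the sign of its $m$-th velocity. Then $x$ moves with constant velocity $(a/2,b/2)$.

Take as a cross-section the states arriving at height $1$ from below. If $x\notin P$, the ball bounces off the ceiling. If $x\in P$, it spends time $2$ in the upper box. There its horizontal motions, with speed $a$ in $[0,a]$ and speed $b$ in $[0,b]$, both have period $2$. So it comes back into the cube with the same horizontal state. In either case it then needs time $2/c$ to reach the floor and return to height $1$, and in this time $x$ advances by $\alpha$. Volume corresponds to a constant multiple of Lebesgue measure under the roof.
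\end{proof}

For fixed $c$ the rectangle $P$ has corners $\pm\frac c2\alpha$, so it moves with $\alpha$. We check that this does not affect Section \ref{sec:decay}.

\begin{lem}\label{lem:moving}
Fix $c\notin\Z$. For almost every $\alpha\in(0,1/c)^2$, the roof in Lemma \ref{lem:unfold} satisfies $\|G^\lambda_{n,\rho_n}\|_2\to0$ for all $\lambda\notin\frac12\Z$.
\end{lem}

\begin{proof}
Let $\alpha$ range over a small closed dyadic square $\mathcal U\subset(0,1/c)^2$. Let $X_m$ be the circle $\{x_m=0\}$ and let $X=X_1\cup X_2$. As patches take the four circles $X_m\pm\frac c2\alpha$, and let $Z_m$ consist of the two that are parallel to $X_m$. Take $\Gamma_m=\frac c2\alpha+\Gamma_m^0$, where $\Gamma_m^0\subset X_m$ is a fixed short segment, chosen so that $\Gamma_m$ lies in the interior of a side of $P$ for all $\alpha\in\mathcal U$. The jumps have size $2$. The estimates \eqref{eq:jump}--\eqref{eq:chi2}, and hence Lemma \ref{lem:drift} and \eqref{eq:coarse}, hold with constants uniform on $\mathcal U$. It remains to examine the two proofs in which $\alpha$ varies.

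In Lemma \ref{lem:regular}, the set $D_{m,r}$ is now a translate of a fixed set. Translating it does not change the measure in \ref{reg:hit}, so the integral of that measure over $\mathcal U$ is still $O(\eta^2)$. Let $Y$ be the $8Kr$-neighborhood of $X$. The $i$-th term in \ref{reg:sep} is at most
$$2\sum_{\omega\in\{0,c,-c\}}\big|Y\cap\big(Y-(i+\omega)\alpha\big)\big|.$$
Since $c\notin\Z$ and $i\neq0$, the numbers $i+\omega$ are bounded away from zero. So for $\alpha$ uniform in $\mathcal U$, the point $(i+\omega)\alpha$ has uniformly bounded density on $\T^2$. Each term therefore has mean $O(K^2r^2)$, as before.

In Lemma \ref{lem:blocked}, write a point of $\Gamma_m$ as $y=\frac c2\alpha+y^0$ with $y^0\in\Gamma_m^0$. Then
$$\dist(y+i\alpha,Z_m)=\min_{\omega\in\{0,c\}}\dist\big(y^0+(i+\omega)\alpha,X_m\big),$$
and on the right $y^0$ and $X_m$ do not depend on $\alpha$. After \eqref{eq:coarse}, the proof used only that the multipliers of $\alpha$ lie in $[N/2,3N]$, which is true of $i+\omega$ for large $N$. So it applies with $y^0$ in place of $y$, and with $\mathcal U$ in place of $[0,1)^k$.
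\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:billiard}]
Apply Lemmas \ref{lem:unfold} and \ref{lem:moving}, Proposition \ref{prop:criterion} and Fubini's theorem. For almost every $(a,b,c)$, the flow is ergodic, and it is mixing unless it has an eigenvalue $j/2$ with $j\in\Z\setminus\{0\}$. An eigenfunction would have the form $e(js/2)u(x)$, where
$$u(x+\alpha)=e\big(j\phi(x)/2\big)u(x)=e(j/c)u(x).$$
Expanding $u$ in a Fourier series gives $j/c\in\Z+\Z\frac ac+\Z\frac bc$. This is impossible when $1,a,b,c$ are rationally independent.
\end{proof}

\begin{thebibliography}{99}

\bibitem{berk} P. Berk, \emph{On disjointness of 3-IETs from mixing and lightly mixing systems}, arXiv:2610.16657.

\bibitem{CD} J. Chaika and D. Davis, \emph{The typical measure preserving transformation is not an interval exchange transformation}, arXiv:1812.10425.

\bibitem{JRS} A. del Junco, M. Rahe and L. Swanson, \emph{Chacon's automorphism has minimal self joinings}, J. Analyse Math. \textbf{37} (1980), 276--284.

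\bibitem{fayad} B. Fayad, \emph{Analytic mixing reparametrizations of irrational flows}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 437--468.

\bibitem{FL1} K. Fr\k{a}czek and M. Lema\'nczyk, \emph{Ratner's property and mild mixing for special flows over two-dimensional rotations}, J. Mod. Dyn. \textbf{4} (2010), 609--635.

\bibitem{FL2} K. Fr\k{a}czek and M. Lema\'nczyk, \emph{A class of mixing special flows over two-dimensional rotations}, Discrete Contin. Dyn. Syst. \textbf{35} (2015), 4823--4829.

\bibitem{FO} N. Friedman and D. Ornstein, \emph{Ergodic transformations induce mixing transformations}, Advances in Math. \textbf{10} (1973), 147--163.

\bibitem{haller} H. Haller, \emph{Rectangle exchange transformations}, Monatsh. Math. \textbf{91} (1981), 215--232.

\bibitem{katok} A. Katok, \emph{Interval exchange transformations and some special flows are not mixing}, Israel J. Math. \textbf{35} (1980), 301--310.

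\bibitem{koch} A. V. Kochergin, \emph{On the absence of mixing in special flows over the rotation of a circle and in flows on a two-dimensional torus}, Soviet Math. Dokl. \textbf{13} (1972), 949--952.

\bibitem{ratner} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. (2) \textbf{118} (1983), 277--313.

\end{thebibliography}

\end{document}
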